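\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,algorithm,algorithmic}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{As}[Thm]{Assumption}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ord}{\mathcal{O}}
\newcommand{\ic}{\mathbin{\square}}

\title[Exact segmentation in near-linear time]{Exact Dynamic Programming in Near-Linear Time\\ for Optimal Segmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the optimal segmentation of a sequence of $n$ real observations, also known as multiple changepoint detection or the one-dimensional Potts problem.
The dynamic program for this problem dates from 1961 and takes quadratic time, as do its pruned variants in the worst case.
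Working in the conjugate domain, we solve it exactly and deterministically, for arbitrary convex losses, with $\ord(n\log^2 n)$ operations on convex functions of one variable.
For least squares, this lowers the worst-case time from $\ord(n^2)$ to $\ord(n\log^2 n)$ when segments are penalized, and from $\ord(kn^2)$ to $\ord(kn\log^2 n)$ when their number is limited to $k$.
We also obtain near-linear time for the absolute, quantile, and Huber losses, and for the one-dimensional Mumford--Shah model.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Splitting a sequence of $n$ observations into homogeneous segments is a basic task in statistics, signal processing, and databases.
Its exact solution rests on the dynamic programming (DP) recursion
\begin{equation}\label{eq:DP}
J(t)=\min_{0\le s<t}\big\{c_s+C(s,t)\big\},\qquad t=1,\ldots,n,
\end{equation}
where $C(s,t)$ is the cost of fitting one segment to the observations $s+1,\ldots,t$, and $c_s$ is the cost of what precedes that segment.
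The problem goes back to Fisher~\cite{Fisher58} and the recursion to Bellman~\cite{Bellman61}.
Enumeration takes $\ord(n^2)$ time when each segment incurs a penalty~\cite{Jackson05}, and $\ord(kn^2)$ time when $k$ segments are allowed~\cite{Auger89,Jagadish98}.

Much work has gone into avoiding this enumeration.
Candidates $s$ can be pruned using inequalities between segment costs, as in PELT~\cite{Killick12}, by comparing them as functions of the segment parameter, as in pDPA and FPOP~\cite{Johnson13,Rigaill15,Maidstone17}, or by Lagrangian duality~\cite{Runge25}.
These methods are exact and often very fast, but their worst-case bounds remain quadratic.
The same is true for robust convex losses~\cite{Weinmann15,Fearnhead19} and for piecewise smooth fits~\cite{Hohm15}.
Near-linear bounds are known for approximate solutions~\cite{Guha06} and, using convex hulls, for the detection of a single change~\cite{Romano23}.
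They are also known for \emph{sorted} observations, where $C$ has the Monge property~\cite{Wilber88,Wu91}; see~\cite{Chi26} for a recent $\ord(n\log n)$ bound that holds for every $k$.
That property fails already for the sequence $(0,1,0)$, whose least-squares costs satisfy $C(0,2)+C(1,3)=1>2/3=C(0,3)+C(1,2)$.
To our knowledge, it has remained open whether an arbitrary sequence can be segmented exactly in near-linear time, even for least squares.

Our starting point is the conjugate value iteration of Kolarijani, Max, and Mohajerin Esfahani~\cite{Kolarijani21}.
For control problems with separable cost, they turn the minimization over the input into an addition of conjugates, an idea with roots in~\cite{Bellman62}.
The linear-time Legendre transform~\cite{Lucet97} then reduces the cost of a DP step from a product of two sizes to their sum; see~\cite{Girard26} for a recent use of such transforms in energy storage.
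As noted in~\cite{Kolarijani21}, conjugation sees only the convex envelope of the value function, so non-convex problems incur a duality gap.
Segmentation is a control problem of the same separable form, but the fixed cost of a change makes it non-convex.

We avoid the gap by using the addition rule to \emph{compare} the convex pieces of the value function.
A piece that does not contribute to the convex envelope at one time may well contribute later.
However, it cannot have contributed \emph{earlier}.
Pruning by convex envelopes is therefore exact if the queries are answered in reverse order of time.

The remaining ingredients are known.
The division of \eqref{eq:DP} into blocks is standard; see, e.g.,~\cite{Kunnemann17}.
The linear bound on the number of pieces is a Davenport--Schinzel argument~\cite{Sharir95}, and is due to Rigaill~\cite{Rigaill15} for piecewise constant fits.
Uncrossing of trajectories is the usual submodularity argument~\cite{Topkis78}.
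Scheduling deletions by certificates on consecutive triples follows Skyum's algorithm for farthest-point Voronoi diagrams~\cite{Skyum91} and kinetic data structures~\cite{Basch99}.

\medskip
\noindent\textbf{Main contribution.}
We answer the question above affirmatively with the \emph{conjugate segmentation} (ConjSeg) algorithm. In particular:
\begin{itemize}
\item[(i)] we prove that ConjSeg is exact for arbitrary convex losses and truncated convex penalties on the increments of the fit, with no statistical or general-position assumption (Theorem~\ref{thm:exact});
\item[(ii)] we show that it uses $\ord(n\log^2n)$ primitive operations, each involving at most three convex functions of one variable (Theorem~\ref{thm:complexity});
\item[(iii)] we implement the primitives for the standard models, which gives the bounds in Table~\ref{tab} (Theorem~\ref{thm:time});
\item[(iv)] as a complement, we derive truly subquadratic bounds for multivariate data and for segmented regression in fixed dimension from known geometric data structures (Theorem~\ref{thm:vector}).
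\end{itemize}

\begin{table}[h]
\caption{Worst-case time for exact segmentation of $n$ real observations.}\label{tab}
\centering
\begin{tabular}{lll}
\toprule
Problem & Previous & ConjSeg\\
\midrule
Least squares, penalized & $\ord(n^2)$ \cite{Jackson05,Maidstone17} & $\ord(n\log^2n)$\\
Least squares, $k$ segments & $\ord(kn^2)$ \cite{Jagadish98,Rigaill15} & $\ord(kn\log^2n)$\\
Mumford--Shah & $\ord(n^2)$ \cite{Hohm15} & $\ord(n\log^2n)$\\
Absolute, quantile, Huber loss & $\ord(n^2)$ \cite{Weinmann15,Fearnhead19} & $\ord(n\log^3n)$\\
\bottomrule
\end{tabular}
\end{table}

\noindent\textbf{Paper organization.}
Section~\ref{sec:primal} states the problem and recalls its standard solution.
Section~\ref{sec:conj} develops the conjugate approach, the algorithm, and its analysis.
Section~\ref{sec:ex} discusses specific models, and Section~\ref{sec:final} the limitations of the results.
The proofs are collected in Appendix~\ref{sec:proofs}.

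\medskip
\noindent\textbf{Notations.}
For $f:\R\to\R\cup\{\infty\}$, the conjugate is $f^*(p)=\sup_x\{px-f(x)\}$.
We have $f^{**}\le f$, with equality if $f$ is proper, closed, and convex.
The infimal convolution is $(f\ic g)(x)=\inf_u\{f(x-u)+g(u)\}$.
For proper functions that are bounded below, the definitions give
\begin{equation}\label{eq:rules}
(f\ic g)^*=f^*+g^*,\qquad (\min\{f,g\})^*=\max\{f^*,g^*\}.
\end{equation}
The indicator $\iota_{\I}$ is $0$ on the set $\I$ and $\infty$ elsewhere, and $\iota_0=\iota_{\{0\}}$.
We read $\infty\cdot u^2$ as $\iota_0(u)$.
The symbols $\wedge$ and $\vee$ denote componentwise minimum and maximum.
Time is measured in the real RAM model, where arithmetic operations, square roots, and comparisons have unit cost.

\section{Segmentation in primal domain}\label{sec:primal}

We study the problem
\begin{equation}\label{eq:prob}
\min_{x\in\R^n}\ \sum_{t=1}^n\ell_t(x_t)+\sum_{t=2}^n\min\big\{g_t(x_t-x_{t-1}),\,\beta\big\},
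\end{equation}
where the state $x_t$ is the fitted value at time $t$, the loss $\ell_t$ measures its disagreement with the data, $g_t$ penalizes variation within a segment, and $\beta\ge0$ is the price of starting a new segment.
The choice $g_t=\iota_0$ gives piecewise constant fits.
If in addition $\ell_t(x)=(x-y_t)^2$, we obtain least-squares segmentation of $y_1,\ldots,y_n$.

\begin{As}[Problem class]\label{as:class}
There is a given compact interval $\X$ such that, for all $t$:
\begin{enumerate}[label=(\roman*)]
\item $\ell_t:\R\to\R$ is convex and has a minimizer in $\X$;
\item $g_t:\R\to[0,\infty]$ is closed and convex, $g_t(0)=0$, and $g_t^*$ is finite on $\R$.
\end{enumerate}
\end{As}

This assumption is in force throughout, except in Section~\ref{sec:vector}.
For $0\le s<t\le n$, the segment cost is
\[
C(s,t)=\min_{x_{s+1},\ldots,x_t}\ \sum_{\tau=s+1}^{t}\ell_\tau(x_\tau)+\sum_{\tau=s+2}^{t}g_\tau(x_\tau-x_{\tau-1}).
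\]
Projecting a trajectory onto $\X$ does not increase any loss and multiplies each increment by a factor in $[0,1]$.
Hence the minimum is attained by a trajectory in $\X$.
For the same reason, finiteness of $g_t^*$ is no restriction: we may set $g_t(u)=\infty$ whenever $|u|$ exceeds the length of $\X$.

The optimal value of \eqref{eq:prob} is the value $J(n)$ of the recursion \eqref{eq:DP} with $c_0=0$ and $c_s=J(s)+\beta$ for $s\ge1$.
In the \emph{$k$-segment problem}, we instead minimize the sum of the segment costs over partitions into at most $k$ segments.
Its value functions start from $J_1(t)=C(0,t)$, and $J_k$ is given by \eqref{eq:DP} with $c_0=0$ and $c_s=J_{k-1}(s)$.
In both cases, $c_s$ is a real number that is available in constant time once $J(s)$ is known.
We use nothing else about it.

The quadratic cost of \eqref{eq:DP} comes from pairing many candidates $s$ with many queries $t$.
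We isolate this difficulty in the \emph{block operation}: given $0\le l<m\le r\le n$ and $c_l,\ldots,c_{m-1}$, compute
\begin{equation}\label{eq:block}
B(t)=\min_{l\le s<m}\big\{c_s+C(s,t)\big\},\qquad t=m,\ldots,r.
\end{equation}
For a block of size $N=r-l+1$, enumeration evaluates $\ord(N^2)$ segment costs.

\section{Near-linear complexity via conjugate duality}\label{sec:conj}

We first describe the structure of the block operation in the conjugate domain.
We then turn this structure into an algorithm, analyze it, and implement its primitives.

\subsection{Block operation in conjugate domain}

Fix $l<m\le r$.
Every segment in \eqref{eq:block} contains the time $m$, so we condition on the state $x_m$.
For $l\le s<m$, define
\begin{equation}\label{eq:F}
F_s(x)=c_s+\min\Big\{\sum_{\tau=s+1}^{m-1}\ell_\tau(x_\tau)+\sum_{\tau=s+2}^{m}g_\tau(x_\tau-x_{\tau-1})\ :\ x_m=x\Big\}.
\end{equation}
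Each $F_s$ is finite and convex on $\R$, and hence continuous.
Their minimum is generally not convex, but it has few convex pieces.

\begin{Prop}[Convex pieces]\label{prop:pieces}
For $l\le s<s'<m$, the set $\{x:F_s(x)<F_{s'}(x)\}$ is an interval, possibly empty.
Moreover, there are $P\le2(m-l)-1$ nonempty compact intervals $\I_1,\ldots,\I_P$ and indices $s_1,\ldots,s_P\in[l,m-1]$ such that
\begin{equation}\label{eq:pieces}
\bigcup_j\I_j=\X,\qquad \max\I_j\le\min\I_{j+1},\qquad F_{s_j}=\min_{l\le s<m}F_s\ \text{ on }\I_j.
\end{equation}
\end{Prop}

We refer to $(s_j,\I_j)$ as \emph{piece} $j$.
The rest of this subsection holds for any list of pieces satisfying \eqref{eq:pieces}.
We propagate each piece separately by setting
\begin{subequations}\label{eq:H}
\begin{align}
H_{j,m}&=F_{s_j}+\iota_{\I_j}+\ell_m,\\
H_{j,t}&=(H_{j,t-1}\ic g_t)+\ell_t,\qquad m<t\le r.
\end{align}
\end{subequations}
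Thus, $H_{j,t}(z)$ is $c_{s_j}$ plus the least cost of a segment from $s_j+1$ to $t$ with $x_m\in\I_j$ and $x_t=z$.
These functions are proper and convex.
Their conjugates are finite by \eqref{eq:rules}, since $\I_j$ is compact, $g_t^*$ is finite, and $\ell_t$ is bounded below.
We have
\begin{equation}\label{eq:Bconj}
B(t)=\min_j\ \min_z H_{j,t}(z)=-\max_j H^*_{j,t}(0).
\end{equation}
Indeed, $\min H_{j,t}\ge c_{s_j}+C(s_j,t)\ge B(t)$ for each $j$.
Conversely, some optimal trajectory in \eqref{eq:block} has $x_m\in\X$, so $x_m\in\I_j$ for some $j$.
By \eqref{eq:pieces}, its part before time $m$ can be replaced by the one attaining $F_{s_j}(x_m)$ at no extra cost.

Two properties allow us to evaluate \eqref{eq:Bconj} while inspecting only a few pairs $(j,t)$.
The first is that the conjugates inherit the order of the intervals.

\begin{Prop}[Single crossing]\label{prop:cross}
For $i<j$ and $m\le t\le r$, the function $H^*_{j,t}-H^*_{i,t}$ is nondecreasing on $\R$.
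\end{Prop}

For three pieces $j^-<j<j^+$, we say that $j$ is \emph{hidden by $j^-$ and $j^+$ at time $t$} if
\begin{equation}\label{eq:hidden}
H^*_{j,t}(p)\le\max\big\{H^*_{j^-,t}(p),\,H^*_{j^+,t}(p)\big\},\qquad\forall p\in\R.
\end{equation}
In the primal domain, this says that piece $j$ lies on or above the convex envelope of the other two.
Once such pieces are removed, the best piece can be found by binary search.

\begin{Cor}[Unimodality]\label{cor:uni}
Let $j_1<\cdots<j_q$ be pieces such that no $j_a$ with $1<a<q$ is hidden by $j_{a-1}$ and $j_{a+1}$ at time $t$.
Put $v_a=\min H_{j_a,t}$.
Then, for $1<a<q$, the inequality $v_{a-1}\le v_a$ implies $v_a<v_{a+1}$.
\end{Cor}

The second property is the central one.

\begin{Prop}[Backward pruning]\label{prop:back}
If $j$ is hidden by $j^-$ and $j^+$ at time $t$, then it is hidden by them at every time $t'$ with $m\le t'\le t$.
\end{Prop}

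One step of \eqref{eq:H} consists of two additions.
The first adds the same function $g_t^*$ to all conjugates, which has no effect on \eqref{eq:hidden}.
The second adds the same convex function $\ell_t$ in the primal domain, which can expose a piece but cannot hide one.

\begin{Rem}[Forward pruning fails]
Take three pieces supported at the points $-1,0,1$, with values $0,1,0$.
The middle one is hidden.
After the loss $2x^2$ is added, it is the unique best piece, with value $1$.
Discarding it beforehand would give the value $2$, while propagating the convex envelope would give $0$.
\end{Rem}

\subsection{ConjSeg algorithm}

The algorithm accesses the problem data only through three operations, whose implementation is the subject of Section~\ref{sec:prim}.

\begin{As}[Primitives]\label{as:prim}
In each block, the following operations are available:
\begin{enumerate}[label=(P\arabic*)]
\item given $s<s'$, return the interval $\{x\in\X:F_s(x)<F_{s'}(x)\}$;
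\item given a piece $j$ and a time $t$, return $\min H_{j,t}$;
\item given three pieces and a time $t$, decide whether \eqref{eq:hidden} holds.
\end{enumerate}
\end{As}

Algorithm~\ref{alg} solves \eqref{eq:DP} by divide and conquer.
In each block, it keeps an ordered list $\LL$ of pieces and treats the queries from last to first.
For an interior element $j$ of $\LL$, let $e(j)$ be the largest $t\in[m,r]$ at which $j$ is hidden by its two current neighbors, with $e(j)=m-1$ if there is no such $t$.
By Proposition~\ref{prop:back}, $j$ is hidden by its neighbors at time $t$ exactly when $t\le e(j)$.
In particular, $e(j)$ is found by binary search over $t$ using (P3).

\begin{algorithm}[t]
\caption{ConjSeg: Exact segmentation in conjugate domain}\label{alg}
\begin{algorithmic}[1]
\REQUIRE primitives (P1)--(P3); the rule for computing $c_s$.
\ENSURE the solution $J(1),\ldots,J(n)$ of \eqref{eq:DP}.
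\STATE set $J(t)\gets\infty$ for $t=1,\ldots,n$, and call $\textsc{Solve}(0,n)$.
\item[] \textit{procedure} $\textsc{Solve}(l,r)$:
\IF{$l=r$}
\STATE compute $c_l$ and return;
\ENDIF
\STATE $m\gets\lfloor(l+r)/2\rfloor+1$; call $\textsc{Solve}(l,m-1)$;
\item[] \textit{block operation:}
\STATE compute the pieces of Proposition~\ref{prop:pieces};\label{line:pieces}
\STATE $\LL\gets(1,\ldots,P)$; compute $e(j)$ for each interior $j$;
\FOR{$t=r,r-1,\ldots,m$}
\WHILE{some interior $j\in\LL$ has $e(j)\ge t$}
\STATE delete $j$, and recompute $e$ for those of its two neighbors that are interior;
\ENDWHILE
\STATE by binary search, find the first $j\in\LL$ whose successor $j^+$ satisfies $\min H_{j,t}\le\min H_{j^+,t}$, taking the last element if there is none;\label{line:search}
\STATE $J(t)\gets\min\{J(t),\,\min H_{j,t}\}$;
\ENDFOR
\STATE call $\textsc{Solve}(m,r)$.
\end{algorithmic}
\end{algorithm}

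\subsection{Analysis of ConjSeg algorithm}

We begin with correctness.
Although \eqref{eq:prob} is non-convex, no duality gap arises.

\begin{Thm}[Exactness]\label{thm:exact}
Let Assumptions~\ref{as:class} and~\ref{as:prim} hold.
Then Algorithm~\ref{alg} computes the solution of \eqref{eq:DP}.
If $s_j$ is recorded whenever $J(t)$ decreases, it also returns a minimizer in \eqref{eq:DP} for each $t$, and hence an optimal segmentation.
\end{Thm}

Next, we count operations.

\begin{Thm}[Complexity]\label{thm:complexity}
Let Assumptions~\ref{as:class} and~\ref{as:prim} hold.
A block operation of size $N$ uses $\ord(N\log N)$ primitives and $\ord(N\log N)$ additional time.
Consequently, problem~\eqref{eq:prob} is solved with $\ord(n\log^2n)$ primitives and additional time, and the $k$-segment problem with $\ord(kn\log^2n)$.
\end{Thm}

These bounds do not depend on $\beta$, on the number of changes in the data, or on how many candidates would survive the usual pruning rules.

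\subsection{Implementation of the primitives}\label{sec:prim}

For the following three classes, each primitive takes constant or polylogarithmic time.

\begin{Thm}[Running time]\label{thm:time}
Under Assumption~\ref{as:class}, problem~\eqref{eq:prob} can be solved exactly by a deterministic algorithm within the following worst-case times, including all preprocessing.
\begin{enumerate}[label=(\roman*)]
\item \emph{Quadratic costs:} $\ord(n\log^2n)$, if $\ell_t(x)=w_t(x-y_t)^2$ with $w_t>0$, and $g_t(u)=\lambda_tu^2$ with $\lambda_t\in(0,\infty]$.
\item \emph{Piecewise quadratic losses:} $\ord(n\log^3n)$, if $g_t=\iota_0$ and each $\ell_t$ is given by $\ord(1)$ polynomials of degree at most two on consecutive intervals.
\item \emph{Arbitrary convex losses on a grid:} $\ord(E\,n\log^2n\log^2K)$, if $g_t=\iota_0$, the states are restricted to $K\ge2$ values $\theta_1<\cdots<\theta_K$, and each $\theta_i$ and each sum $\sum_{\tau=s+1}^t\ell_\tau(\theta_i)$ can be evaluated in time $E\ge1$.
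\end{enumerate}
For the $k$-segment problem, each bound is multiplied by $k$.
\end{Thm}

\section{Examples and extensions}\label{sec:ex}

We now apply Theorem~\ref{thm:time} to the models of Table~\ref{tab} and some related ones, and then consider vector-valued states.

\subsection{Example 1 -- Least squares}

Part~(i) with $w_t=1$ and $\lambda_t=\infty$ is the change-in-mean problem treated by PELT and FPOP.
Its $k$-segment version is the V-optimal histogram problem~\cite{Jagadish98}.
The spike inference problem of~\cite{Jewell18} minimizes $\sum_t(z_t-y_t)^2+\beta\,|\{t\ge2:z_t\ne\gamma z_{t-1}\}|$ over $z\in\R^n$, for a given $\gamma\in(0,1)$.
The substitution $z_t=\gamma^tx_t$ turns it into part~(i) with weights $w_t=\gamma^{2t}$.

\subsection{Example 2 -- Piecewise smooth fits}

Part~(i) with finite $\lambda_t$ is the discrete one-dimensional Mumford--Shah model, also called the weak string~\cite{Blake87}.
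Here the infimal convolution in \eqref{eq:H} is nontrivial.
In the conjugate domain, it adds $p^2/(4\lambda_t)$ to every piece.

\subsection{Example 3 -- Robust losses and likelihoods}

The absolute, quantile, and Huber losses fall under part~(ii).
For a one-parameter exponential family, $\ell_t(x)=w_tA(x)-y_tx$ with $w_t>0$ and $A$ convex.
This includes the Poisson model used in Bayesian blocks~\cite{Scargle13}.
A sum of consecutive losses then costs one evaluation of $A$ and $\ord(1)$ operations on prefix sums.
Part~(iii) gives the exact optimum over a uniform grid of $2^b$ parameter values with $\ord(b^2n\log^2n)$ such evaluations.

\subsection{Extension -- Vector-valued states}\label{sec:vector}

For states in $\R^d$, the pieces have no linear order, and ConjSeg does not apply.
The block operation can still be handled by geometric data structures, with weaker bounds.
As is customary for these structures, roots of polynomials of bounded degree have unit cost in this result.

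\begin{Thm}[Fixed dimension]\label{thm:vector}
Fix $d\ge2$, and let $C(s,t)=\min_{x\in\R^d}\sum_{\tau=s+1}^t\ell_\tau(x)$.
\begin{enumerate}[label=(\roman*)]
\item If $\ell_t(x)=\|x-y_t\|_2^2$, then \eqref{eq:DP} can be solved in time $\ord(n^{2-2/(h+1)+\varepsilon})$ for every $\varepsilon>0$, where $h=\lfloor(d+3)/2\rfloor$.
\item If $\ell_t(x)=(\langle z_t,x\rangle-y_t)^2$, then \eqref{eq:DP} can be solved in time $\ord(n^{2-\delta})$ for some $\delta=\delta(d)>0$.
\end{enumerate}
\end{Thm}

The exponent in part~(i) is $4/3+\varepsilon$ for $d=2$ and $3/2+\varepsilon$ for $d\in\{3,4\}$.
Part~(ii) covers discontinuous piecewise polynomial regression of fixed degree.

\section{Final remarks}\label{sec:final}

We showed that the segmentation recursion with a scalar state and convex costs can be solved exactly with a near-linear number of primitive operations.
For the penalized problems of Table~\ref{tab}, the resulting time is optimal up to logarithmic factors, since the input must be read.
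We close with what the results leave open.

\medskip
\noindent\textbf{Logarithmic factors and dependence on $k$.}
We prove no superlinear lower bound.
In particular, we do not know whether the factor $\log^2n$, or the factor $k$ for the $k$-segment problem, is necessary.

\medskip
\noindent\textbf{Non-convex losses and higher dimensions.}
Proposition~\ref{prop:back} needs convex losses, so bounded losses such as the biweight loss of~\cite{Fearnhead19} are not covered.
Its proof does not use that the state is scalar, but those of Propositions~\ref{prop:pieces} and~\ref{prop:cross} do.
Near-linear time for $d\ge2$ remains open.

\medskip
\noindent\textbf{Relation to existing pruning methods.}
Like the quadratic bounds they improve, our bounds count operations on real numbers.
We have not studied rounding errors or run experiments, and we do not claim that ConjSeg is faster than FPOP on typical data.
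Unlike FPOP, it also reads ahead, since the queries of a block are answered in reverse order.

\appendix

\section{Technical proofs}\label{sec:proofs}

Finiteness of $g_t^*$ means that $g_t$ grows superlinearly.
The losses are continuous and bounded below.
Hence, whenever one state of a trajectory is confined to a compact set, the finite optima below are attained, also in the presence of a linear term.
We use the following standard fact twice.

\begin{Lem}[Uncrossing]\label{lem:uncross}
Let $\Gamma(x)$ be a sum of terms of the form $\ell_\tau(x_\tau)$ and $g_\tau(x_\tau-x_{\tau-1})$.
For any two trajectories $x,x'$ on the same time interval,
\[
\Gamma(x\wedge x')+\Gamma(x\vee x')\le\Gamma(x)+\Gamma(x').
\]
\end{Lem}

\begin{proof}
The terms $\ell_\tau$ agree on the two sides.
So do the terms $g_\tau$, unless the trajectories strictly change order between times $\tau-1$ and $\tau$.
Suppose that $x_{\tau-1}<x'_{\tau-1}$ and $x_\tau>x'_\tau$; the other case is symmetric.
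The new increments are $x'_\tau-x_{\tau-1}$ and $x_\tau-x'_{\tau-1}$.
They lie between the old increments $x'_\tau-x'_{\tau-1}$ and $x_\tau-x_{\tau-1}$ and have the same sum.
Convexity of $g_\tau$ gives the inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pieces}}

Let $s<s'$ and $a=s'+1\le m$. Define
\[
W(z,x)=\inf\Big\{\sum_{\tau=a}^{m-1}\ell_\tau(x_\tau)+\sum_{\tau=a+1}^{m}g_\tau(x_\tau-x_{\tau-1})\ :\ x_a=z,\ x_m=x\Big\},
\]
which is $\iota_0(x-z)$ if $a=m$.
Let $f$ be the finite convex function given by \eqref{eq:F} for the candidate $s$, with $a$ in place of $m$. Then
\[
F_s(x)=\min_z\{f(z)+W(z,x)\},\qquad F_{s'}(x)=\min_z\{c_{s'}+W(z,x)\}.
\]
The set $\mathbb{A}=\{z:f(z)<c_{s'}\}$ is an interval.

Suppose that $\xi_1<\xi_2<\xi_3$ and that $F_s<F_{s'}$ at $\xi_1$ and $\xi_3$.
Let $z_1,z_3$ attain $F_s(\xi_1),F_s(\xi_3)$, and let $z_2$ attain $F_{s'}(\xi_2)$.
For $i\in\{1,3\}$, we have
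\[
f(z_i)+W(z_i,\xi_i)<F_{s'}(\xi_i)\le c_{s'}+W(z_i,\xi_i),
\]
so $z_1,z_3\in\mathbb{A}$.
If $z_2\in\mathbb{A}$, then $F_s(\xi_2)\le f(z_2)+W(z_2,\xi_2)<F_{s'}(\xi_2)$.
Otherwise, $z_2<z_1$ or $z_2>z_3$.
Choose $i=1$ in the first case and $i=3$ in the second.
The pairs $(z_i,z_2)$ and $(\xi_i,\xi_2)$ are then oppositely ordered, and Lemma~\ref{lem:uncross} gives
\[
W(z_2,\xi_i)+W(z_i,\xi_2)\le W(z_i,\xi_i)+W(z_2,\xi_2).
\]
Adding $c_{s'}+f(z_i)$ yields $F_{s'}(\xi_i)+F_s(\xi_2)\le F_s(\xi_i)+F_{s'}(\xi_2)$.
Hence $F_s(\xi_2)<F_{s'}(\xi_2)$ in this case too, which proves the first statement.

Now label each $x\in\X$ by the largest $s$ that minimizes $F_s(x)$.
By the first statement, $\X$ splits into finitely many maximal intervals of constant label, some of which may be points.
If two points have label $s$ and $s'>s$, then $F_s<F_{s'}$ at both points, and therefore between them.
Thus, the sequence of labels has no subsequence $s,s',s$ with $s<s'$.
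In particular, its smallest label occurs only once.
Deleting that label, and merging its neighbors if they are equal, shortens the sequence by at most two and preserves this property.
By induction, the length is at most $2(m-l)-1$.
The closures of the intervals satisfy \eqref{eq:pieces}, because the functions $F_s$ are continuous.
\qed

\subsection{Proof of Proposition~\ref{prop:cross}}

For $x=(x_m,\ldots,x_t)$, let $\Gamma(x)=\sum_{\tau=m}^t\ell_\tau(x_\tau)+\sum_{\tau=m+1}^tg_\tau(x_\tau-x_{\tau-1})$.
By \eqref{eq:H},
\[
H^*_{j,t}(p)=\max\big\{px_t-F_{s_j}(x_m)-\Gamma(x)\ :\ x_m\in\I_j\big\}.
\]
Let $i<j$ and $p<p'$.
Let $x$ attain $H^*_{i,t}(p')$, and let $x'$ attain $H^*_{j,t}(p)$.
Since $x_m\le x'_m$, the trajectory $x\wedge x'$ starts at $x_m\in\I_i$, and $x\vee x'$ starts at $x'_m\in\I_j$.
Also,
\[
p\,(x_t\wedge x'_t)+p'\,(x_t\vee x'_t)\ge p'x_t+px'_t.
\]
Use $x\wedge x'$ as a candidate for $H^*_{i,t}(p)$ and $x\vee x'$ as a candidate for $H^*_{j,t}(p')$.
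With Lemma~\ref{lem:uncross}, we obtain
\[
H^*_{i,t}(p)+H^*_{j,t}(p')\ge H^*_{i,t}(p')+H^*_{j,t}(p).
\]
All four numbers are finite, so this is the claim.
\qed

\subsection{Proof of Corollary~\ref{cor:uni}}

Write $\psi_a=H^*_{j_a,t}$, so that $v_a=-\psi_a(0)$.
Since $j_a$ is not hidden, there is $p$ with $\psi_a(p)>\psi_{a-1}(p)$ and $\psi_a(p)>\psi_{a+1}(p)$.
If $v_{a-1}\le v_a$, then $(\psi_a-\psi_{a-1})(0)\le0$, and Proposition~\ref{prop:cross} forces $p>0$.
Applying that proposition again,
\[
v_a-v_{a+1}=(\psi_{a+1}-\psi_a)(0)\le(\psi_{a+1}-\psi_a)(p)<0,
\]
as required.
\qed

\subsection{Proof of Proposition~\ref{prop:back}}

It suffices to treat $t'=t-1\ge m$.
For $i\in\{j^-,j,j^+\}$, put $A_i=H_{i,t-1}\ic g_t$, so that $H_{i,t}=A_i+\ell_t$.
Let $D=(\min\{A_{j^-},A_{j^+}\})^{**}$.
This function is proper, closed, and convex, with $D^*=\max\{A^*_{j^-},A^*_{j^+}\}$.
Since $\ell_t$ is finite and convex, $D+\ell_t$ is a proper, closed, convex minorant of both $H_{j^-,t}$ and $H_{j^+,t}$.
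Conjugation reverses inequalities, so \eqref{eq:hidden} gives
\[
H^*_{j,t}\le\max\{H^*_{j^-,t},H^*_{j^+,t}\}\le(D+\ell_t)^*.
\]
Conjugating once more, we get $A_j+\ell_t=H_{j,t}\ge H^{**}_{j,t}\ge D+\ell_t$.
We cancel the finite function $\ell_t$ and find $A_j\ge D$, whence $A_j^*\le\max\{A^*_{j^-},A^*_{j^+}\}$.
By \eqref{eq:rules}, $A_i^*=H^*_{i,t-1}+g_t^*$ for all three pieces.
Cancelling the finite function $g_t^*$ gives \eqref{eq:hidden} at time $t-1$.
\qed

\subsection{Proof of Theorem~\ref{thm:exact}}

Consider one block.
We claim that, while the loop is at time $t$,
\begin{equation}\label{eq:inv}
\max_{j\in\LL}H^*_{j,t'}=\max_{1\le j\le P}H^*_{j,t'},\qquad\forall t'\in[m,t].
\end{equation}
This holds initially and is preserved when $t$ decreases.
A piece $j$ is deleted only if $e(j)\ge t$.
By Proposition~\ref{prop:back}, it is then hidden at every $t'\in[m,t]$ by two pieces that are in $\LL$ just after the deletion.
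So each deletion preserves \eqref{eq:inv}.

When the while loop ends, no interior piece is hidden by its neighbors at time $t$.
By Corollary~\ref{cor:uni}, the condition tested in line~\ref{line:search} fails on an initial part of the list and holds on the rest.
The binary search is therefore valid, and it finds a minimizer of $\min H_{j,t}$ over $j\in\LL$.
By \eqref{eq:inv} and \eqref{eq:Bconj}, the minimum is $B(t)$.
Since $B(t)\le c_{s_j}+C(s_j,t)\le\min H_{j,t}$, the candidate $s_j$ attains it.

For the recursion, suppose that on entry to $\textsc{Solve}(l,r)$ the stored value at each $t\in[l,r]$, $t\ge1$, equals $\min_{s<l}\{c_s+C(s,t)\}$.
We show by induction on $r-l$ that, on exit, $J$ and $c$ are correct on $[l,r]$.
If $l=r$, this is \eqref{eq:DP}, or the definition $c_0=0$.
Otherwise, the first recursive call determines $c_l,\ldots,c_{m-1}$, and the block operation then establishes the entry condition for the second call.
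The entry condition holds for $\textsc{Solve}(0,n)$, since an empty minimum is $\infty$.
\qed

\subsection{Proof of Theorem~\ref{thm:complexity}}

For line~\ref{line:pieces}, we compute the labeling from the proof of Proposition~\ref{prop:pieces}.
Split the candidates into an earlier and a later half, label $\X$ recursively for each half, and overlay the two partitions.
By that proposition, the overlay has linearly many cells.
In a cell with labels $s<s'$, one call of (P1) gives the part with label $s$, and the rest has label $s'$.
We then merge adjacent cells with equal labels.
In total, this takes $\ord(N\log N)$ primitives and time.

Store $\LL$ in a balanced search tree with links between neighbors, and the values $e(j)$ in a priority queue.
Each piece is deleted at most once, and a deletion changes at most two other values $e(j)$.
Hence, at most $3P=\ord(N)$ such values are computed, each with $\ord(\log N)$ calls of (P3).
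Each execution of line~\ref{line:search} uses $\ord(\log N)$ calls of (P2).
This proves the bound for one block.

The block sizes sum to at most $n+1$ on each of the $\ord(\log n)$ levels of the recursion, which gives $\ord(n\log^2n)$.
For the $k$-segment problem, $J_1$ is obtained by $n$ calls of (P2) for the single piece $(0,\X)$ of the block $(l,m,r)=(0,1,n)$.
We then run the algorithm $k-1$ times.
\qed

\subsection{Proof of Theorem~\ref{thm:time}}

By Theorems~\ref{thm:exact} and~\ref{thm:complexity}, it suffices to implement the primitives.

\medskip
\noindent\emph{(i) Quadratic costs.}
For $m\le t\le r$, let $G_t(x,z)$ be the least cost of a segment from $m$ to $t$ with $x_m=x$ and $x_t=z$.
We claim that
\[
G_t(x,z)=q_t(x)+\omega_t\big(z-\mu_t(x)\big)^2,
\]
where $q_t$ is a strictly convex quadratic, $\mu_t$ is affine, and $\omega_t\in(0,\infty]$.
For $t=m$, take $q_m=\ell_m$, $\mu_m(x)=x$, and $\omega_m=\infty$.
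Infimal convolution in $z$ with $g_t$ replaces $\omega_{t-1}$ by the number $\omega$ with $1/\omega=1/\omega_{t-1}+1/\lambda_t$.
Adding $\ell_t(z)$ and completing the square then gives
\[
\omega_t=\omega+w_t,\qquad \mu_t=\rho\,\mu_{t-1}+(1-\rho)\,y_t,\qquad q_t=q_{t-1}+\rho\,w_t\,(\mu_{t-1}-y_t)^2,
\]
where $\rho=1/(1+w_t/\omega)\in(0,1]$.
Thus, all $G_t$ of a block are computed in time $\ord(N)$.
The same recursion, started at time $m$ with $q=0$ and run backward to time $s+1$, gives $F_s=c_s+q$.
So all $F_s$ are polynomials of degree at most two, and they too are computed in time $\ord(N)$.

Primitive (P1) is now a quadratic inequality. Moreover,
\[
H^*_{j,t}(p)=\frac{p^2}{4\omega_t}+\max_{x\in\I_j}\big\{p\,\mu_t(x)-q_t(x)-F_{s_j}(x)\big\}.
\]
The maximizer is the projection onto $\I_j$ of an affine function of $p$.
Hence, $H^*_{j,t}$ is given explicitly by polynomials of degree at most two on at most three intervals.
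Primitive (P2) evaluates $-H^*_{j,t}(0)$, and (P3) checks two quadratic inequalities on each of at most seven intervals.
Each primitive takes constant time.

\medskip
\noindent\emph{(ii) Piecewise quadratic losses.}
Write $S_{s,t}=\sum_{\tau=s+1}^t\ell_\tau$. Since $g_t=\iota_0$, we have
\begin{equation}\label{eq:potts}
F_s-F_{s'}=c_s-c_{s'}+S_{s,s'},\qquad H_{j,t}=c_{s_j}+S_{s_j,t}+\iota_{\I_j}.
\end{equation}
The breakpoints of all losses cut $\R$ into $\ord(n)$ cells.
Encode each loss by its coefficient vector on the first cell and the $\ord(1)$ jumps of that vector between consecutive cells.
Store these vectors at the leaves of a balanced binary tree over the cells, with subtree sums at the inner nodes.
Let version $t$ of the tree contain $\ell_1,\ldots,\ell_t$.
By copying the modified paths, we build all versions in time $\ord(n\log n)$.

The polynomial representing $S_{s,t}$ on a cell is a prefix sum in the difference of versions $t$ and $s$.
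Descending both versions together, we obtain at each node, in constant time, the polynomial just left of the point where that node splits.
Thus, retrieving $S_{s,t}$ on a cell takes time $\ord(\log n)$, and so does a binary search on its value or slope.
By \eqref{eq:potts}, (P1) requires three such searches: one for a minimizer of the convex function $S_{s,s'}$ on $\X$, and one for each end of a sublevel set.
Each value $J_1(t)=C(0,t)$ requires one search.

After line~\ref{line:pieces}, we subdivide the pieces at the breakpoints of $\ell_{l+1},\ldots,\ell_r$.
This takes time $\ord(N\log N)$, preserves \eqref{eq:pieces}, and leaves $P=\ord(N)$, so the preceding proofs are unaffected.
Now each $H_{j,t}$ is a single convex polynomial of degree at most two on $\I_j$, and it is retrieved in time $\ord(\log n)$.
Its conjugate is given by at most three such polynomials, so (P2) and (P3) take constant further time.
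Each primitive therefore takes time $\ord(\log n)$.

\medskip
\noindent\emph{(iii) Arbitrary convex losses on a grid.}
Take $\X=[\theta_1,\theta_K]$.
Replace each loss by its piecewise linear interpolant on the grid, extended linearly outside $\X$ steeply enough to be convex with a minimizer in $\X$.
Each segment cost is then attained at a grid point, so it equals the segment cost of the restricted problem.
By \eqref{eq:potts}, only values on $\X$ are ever used.
Binary search over the grid implements (P1), (P2), and the evaluation of $H^*_{j,t}(p)$ at a given $p$, each in time $\ord(E\log K)$.

For (P3), put $u=H^*_{j,t}-H^*_{j^-,t}$ and $v=H^*_{j,t}-H^*_{j^+,t}$.
We must decide whether $\min\{u,v\}$ is positive somewhere.
By Proposition~\ref{prop:cross}, $u$ is nondecreasing and $v$ is nonincreasing.
If $u(p)\le v(p)$, no point left of $p$ has a larger value of $\min\{u,v\}$ than $p$ does.
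If $u(p)>v(p)$, no point right of $p$ has a larger value.

The three conjugates are piecewise linear.
The breakpoints of each are among the slopes of the corresponding primal function on consecutive grid cells.
These slopes form a sorted list whose entries can be evaluated in time $\ord(E)$.
By binary search in the three lists, find the largest entry $p^-$ with $u\le v$ and the smallest entry $p^+$ with $u>v$, using $-\infty$ or $\infty$ if there is none.
This takes time $\ord(E\log^2K)$.
It suffices to examine the closed interval between $p^-$ and $p^+$.
There, $u$ and $v$ are affine, so two further evaluations determine them and decide the test.
\qed

\subsection{Proof of Theorem~\ref{thm:vector}}

We keep the recursion of Algorithm~\ref{alg} and replace the block operation.
If a block of size $N$ takes time $\ord(N^\alpha)$ with $\alpha>1$, the total time is $\ord(n^\alpha)$.

\medskip
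\noindent\emph{(i)}
We use the following result~\cite{Agarwal93,Matousek93}.
Fix $D\ge4$ and $\varepsilon>0$, and let $h=\lfloor D/2\rfloor$ and $N\le M\le N^h$.
An intersection of at most $N$ halfspaces in $\R^D$ can be preprocessed in time $\ord(M^{1+\varepsilon})$ so that the first bounding hyperplane hit by a ray starting inside it is found in time $NM^{-1/h}\log^{\ord(1)}N$.

Let $Y_t=\sum_{\tau\le t}y_\tau$, $Q_t=\sum_{\tau\le t}\|y_\tau\|_2^2$, and $a_s=c_s-Q_s$. Then
\[
c_s+C(s,t)-Q_t=a_s-\frac{\|Y_t-Y_s\|_2^2}{t-s}.
\]
Since $t>s$, a number $v$ is at most this quantity if and only if
\[
a_s\,t+s\,v+2\langle Y_s,Y_t\rangle-\big(vt+\|Y_t\|_2^2\big)\ \ge\ s\,a_s+\|Y_s\|_2^2.
\]
This says that the point $\pi_t(v)=(t,\,v,\,Y_t,\,vt+\|Y_t\|_2^2)\in\R^{d+3}$ lies in a halfspace that depends only on $s$.
The map $\pi_t$ is affine.
Since $C\ge0$, the point $\pi_t(v)$ is interior to all these halfspaces for $v=\min_{l\le s<m}c_s-Q_t-1$.
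As $v$ increases from there, the first hyperplane hit belongs to a minimizer in \eqref{eq:block}.
A block thus needs at most $N$ ray queries with $D=d+3$.
The choice $M=N^{2h/(h+1)}$ gives the stated bound.

\medskip
\noindent\emph{(ii)}
We use the following result~\cite{Chazelle90}.
Given $\nu$ polynomials of bounded degree in a fixed number of variables, one can build, in time polynomial in $\nu$, a decomposition into cells on which their signs are constant and known, so that the cell of a query point is found in time $\ord(\log\nu)$.

Let $\Sigma_t=\sum_{\tau\le t}(z_\tau,y_\tau)(z_\tau,y_\tau)^\top$, so that $C(s,t)=\min_x\,(x,-1)^\top(\Sigma_t-\Sigma_s)(x,-1)$.
The inequality $c_s+C(s,t)\le c_{s'}+C(s',t)$ is a fixed first-order formula in $c_s,c_{s'},\Sigma_s,\Sigma_{s'},\Sigma_t$.
By quantifier elimination, for given $s$ and $s'$ its truth is determined by the signs of $\ord(1)$ polynomials of bounded degree in $\Sigma_t$.

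Divide the candidates of a block into $\ord(N/b)$ groups of size at most $b$.
For each group, build the decomposition for its $\ord(b^2)$ polynomials, and store with each cell the winner of the pairwise comparisons.
This takes time $\ord(b^\kappa)$ per group, for a constant $\kappa=\kappa(d)>1$.
Locating every $\Sigma_t$ in every decomposition solves the block in time $\ord\big((N/b)(b^\kappa+N\log N)\big)$.
With $b=\lceil N^{1/\kappa}\rceil$, this is $\ord(N^{2-1/\kappa}\log N)$.
\qed

\begin{thebibliography}{99}
\small

\bibitem{Agarwal93} P.~K. Agarwal and J.~Matou\v{s}ek. Ray shooting and parametric search. \emph{SIAM J. Comput.}, 22, 1993.

\bibitem{Auger89} I.~E. Auger and C.~E. Lawrence. Algorithms for the optimal identification of segment neighborhoods. \emph{Bull. Math. Biol.}, 51, 1989.

\bibitem{Basch99} J.~Basch, L.~J. Guibas, and J.~Hershberger. Data structures for mobile data. \emph{J. Algorithms}, 31, 1999.

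\bibitem{Bellman61} R.~Bellman. On the approximation of curves by line segments using dynamic programming. \emph{Commun. ACM}, 4, 1961.

\bibitem{Bellman62} R.~Bellman and W.~Karush. Mathematical programming and the maximum transform. \emph{J. SIAM}, 10, 1962.

\bibitem{Blake87} A.~Blake and A.~Zisserman. \emph{Visual Reconstruction}. MIT Press, 1987.

\bibitem{Chazelle90} B.~Chazelle and M.~Sharir. An algorithm for generalized point location and its applications. \emph{J. Symbolic Comput.}, 10, 1990.

\bibitem{Chi26} S.~Chi and J.~Lian. A deterministic $O(n\log n)$ algorithm for fixed-link shortest paths in concave Monge graphs. arXiv:2611.37194, 2026.

\bibitem{Fearnhead19} P.~Fearnhead and G.~Rigaill. Changepoint detection in the presence of outliers. \emph{J. Amer. Statist. Assoc.}, 114, 2019.

\bibitem{Fisher58} W.~D. Fisher. On grouping for maximum homogeneity. \emph{J. Amer. Statist. Assoc.}, 53, 1958.

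\bibitem{Girard26} R.~Girard. Exact value functions and sensitivities for energy storage by fast Legendre transforms. arXiv:2610.31213, 2026.

\bibitem{Guha06} S.~Guha, N.~Koudas, and K.~Shim. Approximation and streaming algorithms for histogram construction problems. \emph{ACM Trans. Database Syst.}, 31, 2006.

\bibitem{Hohm15} K.~Hohm, M.~Storath, and A.~Weinmann. An algorithmic framework for Mumford--Shah regularization of inverse problems in imaging. \emph{Inverse Problems}, 31, 2015.

\bibitem{Jackson05} B.~Jackson, J.~D. Scargle, et al. An algorithm for optimal partitioning of data on an interval. \emph{IEEE Signal Process. Lett.}, 12, 2005.

\bibitem{Jagadish98} H.~V. Jagadish, N.~Koudas, S.~Muthukrishnan, V.~Poosala, K.~Sevcik, and T.~Suel. Optimal histograms with quality guarantees. In \emph{VLDB}, 1998.

\bibitem{Jewell18} S.~Jewell and D.~Witten. Exact spike train inference via $\ell_0$ optimization. \emph{Ann. Appl. Stat.}, 12, 2018.

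\bibitem{Johnson13} N.~A. Johnson. A dynamic programming algorithm for the fused lasso and $L_0$-segmentation. \emph{J. Comput. Graph. Statist.}, 22, 2013.

\bibitem{Killick12} R.~Killick, P.~Fearnhead, and I.~A. Eckley. Optimal detection of changepoints with a linear computational cost. \emph{J. Amer. Statist. Assoc.}, 107, 2012.

\bibitem{Kolarijani21} M.~A.~S. Kolarijani, G.~F. Max, and P.~Mohajerin Esfahani. Fast approximate dynamic programming for infinite-horizon Markov decision processes. In \emph{NeurIPS}, 2021. arXiv:2102.08880.

\bibitem{Kunnemann17} M.~K\"unnemann, R.~Paturi, and S.~Schneider. On the fine-grained complexity of one-dimensional dynamic programming. In \emph{ICALP}, 2017.

\bibitem{Lucet97} Y.~Lucet. Faster than the fast Legendre transform, the linear-time Legendre transform. \emph{Numer. Algorithms}, 16, 1997.

\bibitem{Maidstone17} R.~Maidstone, T.~Hocking, G.~Rigaill, and P.~Fearnhead. On optimal multiple changepoint algorithms for large data. \emph{Stat. Comput.}, 27, 2017.

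\bibitem{Matousek93} J.~Matou\v{s}ek and O.~Schwarzkopf. On ray shooting in convex polytopes. \emph{Discrete Comput. Geom.}, 10, 1993.

\bibitem{Rigaill15} G.~Rigaill. A pruned dynamic programming algorithm to recover the best segmentations with $1$ to $K_{\max}$ change-points. \emph{J. Soc. Fran\c{c}aise Statist.}, 156, 2015.

\bibitem{Romano23} G.~Romano, I.~A. Eckley, P.~Fearnhead, and G.~Rigaill. Fast online changepoint detection via functional pruning CUSUM statistics. \emph{J. Mach. Learn. Res.}, 24, 2023.

\bibitem{Runge25} V.~Runge, C.~Truong, and S.~Quern\'e. DUST: A duality-based pruning method for exact multiple change-point detection. Preprint, 2025.

\bibitem{Scargle13} J.~D. Scargle, J.~P. Norris, B.~Jackson, and J.~Chiang. Studies in astronomical time series analysis. VI. Bayesian block representations. \emph{Astrophys. J.}, 764, 2013.

\bibitem{Sharir95} M.~Sharir and P.~K. Agarwal. \emph{Davenport--Schinzel Sequences and Their Geometric Applications}. Cambridge University Press, 1995.

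\bibitem{Skyum91} S.~Skyum. A simple algorithm for computing the smallest enclosing circle. \emph{Inform. Process. Lett.}, 37, 1991.

\bibitem{Topkis78} D.~M. Topkis. Minimizing a submodular function on a lattice. \emph{Oper. Res.}, 26, 1978.

\bibitem{Weinmann15} A.~Weinmann, M.~Storath, and L.~Demaret. The $L^1$-Potts functional for robust jump-sparse reconstruction. \emph{SIAM J. Numer. Anal.}, 53, 2015.

\bibitem{Wilber88} R.~Wilber. The concave least-weight subsequence problem revisited. \emph{J. Algorithms}, 9, 1988.

\bibitem{Wu91} X.~Wu. Optimal quantization by matrix searching. \emph{J. Algorithms}, 12, 1991.

\end{thebibliography}

\end{document}
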